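\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\kk}{\mathbb{K}}
\newcommand{\qq}{\mathbb{Q}}
\newcommand{\oo}{\mathcal{O}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Frac}{Frac}
\newtheorem{introthm}{Theorem}
\newtheorem{introcor}{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

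\begin{document}

\title{Limits of klt singularities are of klt type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
To any sequence of $n$-dimensional klt singularities we attach a limit, by discarding the functions whose log canonical thresholds tend to zero. We prove an adjunction theorem for this limit: it is a singularity of klt type of dimension at most $n$, and the limits of log canonical thresholds along the sequence are computed on it, to any accuracy, by klt boundaries. Nothing is assumed about local volumes, log discrepancies, embedding dimensions, or coefficients.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Kawamata log terminal singularities play locally the role that Fano varieties play globally, and it is a basic problem to find what finiteness they possess. Moraga deduced from the boundedness of Fano varieties that $\epsilon$-log canonical cone singularities of fixed dimension with bounded isotropies are bounded~\cite{Mor18}. Other boundedness results followed~\cite{HLM20,HLQ23,Zhu24}. They led to the theorem of Xu and Zhuang that a lower bound on the local volume gives boundedness up to degeneration~\cite{XZ24}, which has since been extended to Fano fibrations~\cite{FW26}. These results do not apply to \emph{collapsing} sequences, whose local volumes tend to zero. The $A_m$-singularities already form such a sequence. In this article, we show that every sequence has a limit of klt type, which in general has smaller dimension.

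Let $x_i\in (X_i,\Delta_i)$ be a sequence of $n$-dimensional klt singularities. We fix a non-principal ultrafilter on $\mathbb N$, and take all limits along it. Let $\oo$ be the ultraproduct of the local rings $\oo_{X_i,x_i}$. For $f=(f_i)\in\oo$, we set
\[
c(f):=\lim \lct_{x_i}(X_i,\Delta_i;f_i)\in[0,\infty],\qquad \fp:=\{f\in\oo\mid c(f)=0\},
\]
where the zero function has threshold $0$ and units have threshold $\infty$.

\begin{introthm}\label{main}
The set $\fp$ is a prime ideal, $c(f)$ only depends on $f$ modulo $\fp$, and $\oo_\infty:=\oo/\fp$ is a complete Noetherian normal local ring of dimension at most $n$.

The scheme $X_\infty:=\Spec\oo_\infty$ is of klt type. More precisely, given $\epsilon>0$ and non-zero non-units $f_1,\dots,f_r\in\oo_\infty$, there is an effective $\qq$-divisor $\Delta_\infty$ such that $(X_\infty,\Delta_\infty)$ is klt and
\[
|\lct(X_\infty,\Delta_\infty;f_j)-c(f_j)|\leq\epsilon\qquad\text{for all } j.
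\]
\end{introthm}

Limits of this kind were introduced by de Fernex and Musta\c{t}\u{a} and by Koll\'ar on smooth varieties~\cite{dFM09,Kol08}, and were extended to bounded families of singularities in~\cite{dFEM11}. There the ambient space does not collapse. In our setting the limit need not be $\qq$-Gorenstein, and a boundary appears even if all the $\Delta_i$ vanish (see subsection~\ref{examples}). One may think of $X_\infty$ as a minimal log canonical center which exists only in the limit. Theorem~\ref{main} is then the counterpart of Kawamata's subadjunction~\cite{Kaw98}, together with its inversion. The dimension of the limit measures the collapse.

\begin{introcor}\label{dimension}
We have $\dim X_\infty=n$ if and only if the local volumes of the singularities have a positive limit. If the pairs $(X_i,\Delta_i)$ are $\epsilon$-log canonical for a fixed $\epsilon>0$, then $\dim X_\infty\geq 1$.
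\end{introcor}

The second assertion restates the local case of the main theorem of the preprint~\cite{OAI26}, which is not used anywhere else.

The proof begins with cones. For a klt cone singularity $\Spec R$, we normalize degrees so that the grading has log discrepancy one. Let $\lambda_j$ be the least degree in which $R$ has $j$ algebraically independent functions, and set $\lambda_{n+1}=\infty$. The $\alpha$-invariant is recalled in Definition~\ref{alpha}. Every klt singularity degenerates to a cone whose $\alpha$-invariant is bounded below in terms of $n$.

\begin{introthm}\label{cones}
Let $(\Spec R,\Delta)$ be an $n$-dimensional klt cone singularity whose $\alpha$-invariant is at least $\alpha\in\qq_{>0}$. Assume that $\lambda_{k+1}>\lambda_1+\dots+\lambda_k$ for some $1\le k\le n$. Let $R'\subset R$ consist of the elements which are algebraic over the functions of degree at most $\lambda_k$. Then $\Spec R'$ is a $k$-dimensional cone singularity of klt type, and $R'$ is generated in degrees at most
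\[
5k^{k+1}(8/\alpha)^{k-1}\lambda_1\cdots\lambda_k .
\]
\end{introthm}

The case $k=n$ is an effective form of the very ampleness proved in~\cite{XZ24}. The cases $k<n$ give a boundedness statement with no condition on isotropies, log discrepancies, or volume.

\begin{introcor}\label{bounded}
Fix $n$ and $\alpha,t>0$. On any $n$-dimensional klt cone singularity with $\alpha$-invariant at least $\alpha$, the functions of degree at most $t$ lie in a graded subring of klt type which belongs to a bounded family.
\end{introcor}

The main difficulty in Theorem~\ref{main} is the construction of the boundary. We have no morphism from $X_i$ to the limit, so the canonical bundle formula does not apply. Instead, we produce pluri-anticanonical sections on $X_\infty$ by combining Viehweg's fiber product trick~\cite{Vie83} with Skoda's theorem. The boundary obtained depends on $\epsilon$ and on the $f_j$. We make no claim about limits of minimal log discrepancies.

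\section{Preliminaries}

Varieties are defined over $\cc$, and boundaries have rational coefficients. We use the standard results of~\cite{KM98} freely. A \emph{divisorial valuation} is a positive real multiple of $\ord_E$, for a prime divisor $E$ on a birational model. Log discrepancies are denoted by $A$.

\subsection{Cone singularities}

A \emph{cone singularity} is $X=\Spec R$, where $R=\bigoplus_{j\geq0}R_j\neq\cc$ is a finitely generated normal domain with $R_0=\cc$. We assume that the indices $j$ with $R_j\ne0$ have no common factor. A \emph{degree function} is given by a number $a\in\qq_{>0}$: we put $\deg f=j/a$ if the top homogeneous component of $f$ lies in $R_j$. We write $F_t$ for the space of functions of degree at most $t$.

Let $\overline X={\rm Proj}\,R[z]$ be the projective cone, where $z$ has weight one. The divisor $S=\{z=0\}$ is prime, $\qq$-Cartier and ample, and $X=\overline X\setminus S$. We put $L=aS$. The closure of $\dv_X(f)$ in $\overline X$ is
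\[
Z(f)=\dv_{\overline X}(f)+(\deg f)L .
\]

A \emph{klt cone singularity} is a klt pair $(X,\Delta)$ where $X$ is a cone singularity with vertex $x$ and $\Delta$ is $\cc^*$-invariant. In this case we take $a$ to be the log discrepancy of the valuation at $x$ defined by the grading. A homogeneous generator of $\oo_X(m(K_X+\Delta))$ has weight $ma$, so
\[
K_{\overline X}+\overline\Delta+S\sim_\qq -L .
\]

\begin{definition}\label{alpha}
The \emph{$\alpha$-invariant} of a klt cone singularity is the infimum of $\deg f\cdot\lct_x(X,\Delta;f)$ over the non-constant homogeneous $f\in R$. It is at most $\min\{1,\lambda_1\}$.
\end{definition}

\begin{lemma}\label{basic}
Let $(X,\Delta)$ be an $n$-dimensional klt cone singularity with $\alpha$-invariant at least $\alpha$.
\begin{enumerate}
\item The pair $(\overline X,\overline\Delta+S)$ is plt, and $(\overline X,\overline\Delta+S+\frac{\alpha}{\deg f}Z(f))$ is log canonical for every non-constant homogeneous $f$.
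\item If $R'\subset R$ is a finitely generated subalgebra of dimension $k$, then $\dim(F_t\cap R')\leq\binom{k+\lfloor nt/\alpha\rfloor}{k}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The variety $\overline X\setminus\{x\}$ is the quotient of $(X\setminus\{x\})\times\mathbb A^1$ by a $\cc^*$-action which has finite isotropies and is free in codimension one. This gives (1). If (2) fails, some non-zero $f\in F_t\cap R'$ has multiplicity greater than $nt/\alpha$ at a general point of $X$, and so has threshold less than $\alpha/t$ there. The action degenerates this point to $x$ and $f$ to its top component. This contradicts the semicontinuity of thresholds.
\end{proof}

\subsection{Log discrepancies}

For a rational $q$-form $\theta$ and $u=\ord_E$, let $u(\theta)$ be the order of $\theta$ along $E$ as a section of $\Omega^q(\log E)$. We extend this by homogeneity in $u$. If $u$ is trivial and $\theta\ne0$, we put $u(\theta)=0$. The following lemma is checked in local coordinates.

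\begin{lemma}\label{forms}
We have $u(\theta+\theta')\geq\min\{u(\theta),u(\theta')\}$, $u(\theta\wedge\theta')\geq u(\theta)+u(\theta')$, and $u(df)\geq u(f)$. If $\theta$ is pulled back from a subfield, then $u(\theta)$ can be computed with the restriction of $u$. If $\theta\neq0$ is a wedge of $1$-forms and $\omega$ is a top form, then $\omega=\theta\wedge\eta$ for a form $\eta$ with $u(\eta)=u(\omega)-u(\theta)$.
\end{lemma}

We also apply this notation to formal roots of pluricanonical forms. If $\omega^m$ generates $\oo_X(m(K_X+\Delta))$, then $A_{X,\Delta}(u)=u(\omega)$.

The multiplier ideal $\mathcal J(\fa^t)$ of a klt pair consists of the functions $f$ with $u(f)+A(u)>t\,u(\fa)$ for all divisorial $u$. For a graded sequence of ideals, we put $u(\fa_\bullet)=\inf_m u(\fa_m)/m$.

\begin{theorem}\label{multiplier}
The following statements hold on an $n$-dimensional klt pair.
\begin{enumerate}
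\item {\rm(\cite{Tak06,JoM08})} $\mathcal J((\fa+\fb)^t)=\sum_{t_1+t_2=t}\mathcal J(\fa^{t_1}\fb^{t_2})$. In particular, $\lct_x(\fa+\fb)\leq\lct_x(\fa)+\lct_x(\fb)$.
\item {\rm(\cite{LT81})} If $f$ is integral over $\fa$, then $f^N\in\fa^{N-n}$ for all $N\geq n$.
\item {\rm(\cite{JM12,BJ20})} $\lim_m m\cdot\lct(\fa_m)=\inf_u A(u)/u(\fa_\bullet)$, where $u$ is divisorial and $m$ runs over the indices with $\fa_m\neq0$.
\end{enumerate}
By~\cite{JM12}, statement (3) also holds on a regular excellent $\qq$-scheme, for the thresholds defined by $A(u)+u(\fq)$ in place of $A(u)$, where $\fq$ is a fixed non-zero ideal.
\end{theorem}

We use the canonical bundle formula in the following form~\cite[Theorem 0.2]{Amb04}.

\begin{theorem}\label{cbf}
Let $Y$ be a normal projective variety and $\Theta$ a $\qq$-divisor with $K_Y+\Theta\sim_\qq0$. Let $K$ be a subfield of $\cc(Y)$ which contains $\cc$ and is algebraically closed in $\cc(Y)$. Call a divisorial valuation horizontal if it is trivial on $K$. Assume that $A_{Y,\Theta}(u)>0$ for all horizontal $u$. Assume also that $K$ contains every function $\varphi$ with $u(\varphi)+A_{Y,\Theta}(u)>0$ for all horizontal $u$.

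Then on every sufficiently high smooth projective model $V$ of $K$ we have $K_V+B_V+M_V\sim_\qq0$, where $M_V$ is nef and, for every prime divisor $P$ over $V$,
\[
A_{V,B_V}(P)=\min\{A_{Y,\Theta}(u)\mid u \text{ divisorial},\ u|_K=\ord_P\}.
\]
\end{theorem}

\subsection{Local volumes}

The \emph{local volume} of an $n$-dimensional klt singularity $x\in(X,\Delta)$ is the infimum of $A(v)^n\vol(v)$ over the valuations centered at $x$. It is at most $n^n$~\cite{LiuX19}.

\begin{theorem}\label{degeneration}
There is $\alpha_n\in\qq_{>0}$ with the following property. Every $n$-dimensional klt singularity $x\in(X,\Delta)$ has a valuation $v$ centered at $x$ such that:
\begin{enumerate}
\item $A(v)=1$, and $\vol(v)$ is the local volume;
\item $\alpha_n/v(f)\leq\lct_x(X,\Delta;f)\leq1/v(f)$ for all $f\in\fm_x$;
\item $R={\rm gr}_v\oo_{X,x}$ is the ring of an $n$-dimensional klt cone singularity with $\alpha$-invariant at least $\alpha_n$. It is spanned by elements which are homogeneous both for $v$ and for the cone structure, and on these $v/2\leq\deg\leq2v$.
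\end{enumerate}
\end{theorem}

\begin{proof}
Let $v$ be a minimizer, scaled so that $A(v)=1$. By the stable degeneration theorem~\cite{Blu18,Xu20,LX18,XZ25}, the ring $R$ is finitely generated and carries a torus action and an invariant klt boundary. Its grading is given by a Reeb vector $\xi$ of log discrepancy one, which is again a minimizer. Zhuang's uniform Izumi inequality~\cite[\S3]{Zhu24} states that $\lct_x(f)\geq c(n)A(v)/v(f)$ for a minimizer $v$, with $c(n)>0$. We apply it to $X$ and to $\Spec R$, and we define the cone structure by a rational Reeb vector close to $\xi$.
\end{proof}

\subsection{Examples}\label{examples}

We denote by $\kk$ the ultrapower of $\cc$. It is the residue field of $\oo$.

\begin{example}
Let $X_i=\cc^n/G_i$, where $G_i$ is finite and acts freely in codimension one. Then $\fp$ consists of the sequences of invariants whose multiplicity tends to infinity. The two unbounded sequences of surfaces considered in~\cite{Mor18}, the cones over rational normal curves and the $A_m$-singularities, have limit rings $\kk$ and $\kk[[z]]$. The $D_m$-singularities also have limit ring $\kk[[z]]$, where $z=(x_1x_2)^2$. Here $c(z)=\frac12$, so a boundary is needed to compute thresholds. The limit of $\frac1m(1,1,-1,-2)$ is the formal quotient by the torus with the same weights, which is not $\qq$-Gorenstein.
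\end{example}

\begin{example}
The product in Theorem~\ref{cones} has the right order of growth. For $n,q\geq2$, let $\mu_r$ act on $\cc^n$ with weights $1,-q,\dots,(-q)^{n-1}$, where $r=|1-(-q)^n|$. With the standard grading, the quotient has $\alpha$-invariant at least $1/n$. The invariants $x_j^qx_{j+1}$, with indices modulo $n$, show that $\lambda_n\leq(q+1)/n$. However, $x_1^r$ is a minimal generator of degree $r/n$.

The dependence on $\alpha$ is also necessary. The surface $xy=z^m$ with weights $(1,m-1,1)$ has $\lambda_1=\lambda_2=1$ and a generator of degree $m-1$.
\end{example}

\section{Proof of boundedness}

We first bound the generators of a cone whose volume is known. The idea of creating isolated non-klt centers on the projective cone, under the control of the $\alpha$-invariant, is due to Xu and Zhuang~\cite{XZ24}.

\begin{proposition}\label{generation}
Let $W=\Spec R$ be a $k$-dimensional cone singularity with a degree function. Let $\alpha,\nu\in\qq_{>0}$ satisfy $\alpha^k\nu\leq1$ and $\dim F_t\geq\nu t^k/k!-o(t^k)$. Let $B\geq0$ be a $\qq$-divisor on $\overline W$, not necessarily invariant, with $\lfloor B\rfloor=0$. Assume that $(\overline W,S+B)$ is plt, that $-(K_{\overline W}+S+B)$ is nef, and that $(\overline W,S+B+\frac{\alpha}{\deg f}Z(f))$ is log canonical for all non-constant homogeneous $f$. Then $R$ is generated in degrees at most $5k^{k+1}/(\alpha^{k-1}\nu)$.
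\end{proposition}

\begin{proof}
If $k=1$, then $R=\cc[z]$ with $\deg z\leq1/\nu$. Assume that $k\geq2$, and put
\[
s=\frac{\alpha^{k-1}\nu}{5k^k},\qquad \gamma=\frac{4k^ks^k}{\nu}=\frac45(\alpha s)^{k-1}<1 .
\]
Let $o$ be the vertex and $p\in W$ another point. We will separate them by a function of degree at most $1/s$.

Choose valuations $v_o,v_p$ centered at these points, with log discrepancy one and volume at most $2k^k$. Let $U_j\subset R_j$ be the image of the space of $f\in F_{j/a}$ with $v_o(f),v_p(f)\geq sj/a$. The $U_j$ form a graded subalgebra. Counting the conditions $v_o(f),v_p(f)\geq st$ on $F_t$, we get
\begin{equation}\label{count}
\sum_{j\leq at}\dim U_j\geq(1-\gamma-o(1))\dim F_t .
\end{equation}

Let $(S,B_S)$ be the klt pair given by adjunction. The divisor $D_f=Z(f)|_S$ only depends on the top component of $f$. Let $E$ be a prime divisor over $S$, and put $T=A_{S,B_S}(E)/\alpha$. By adjunction, $\ord_E(D_f)\leq T\deg f$. Let $\eta$ be the largest number in $[0,T]$ such that $\ord_E(D_f)\geq\eta\deg f$ for all non-zero $f\in U_j$ and all $j$.

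Consider the Okounkov body of $L|_S$ for a flag starting with $E$~\cite{LM09}. Its first coordinate is at most $T$, and it vanishes at some point because $L|_S$ is ample. A homothety centered at that point shows that the part where this coordinate is at most $\eta$ has relative volume at least $(\eta/T)^{k-1}$. The Okounkov semigroup of $R$ equidistributes in the cone over the body~\cite{KK12}. Hence \eqref{count} gives $(\eta/T)^{k-1}\leq\gamma$. So $\eta<T$, and
\[
\inf_{j>0,\ 0\ne f\in U_j}\frac{\ord_E(D_f)}{\deg f}=\eta\leq(4/5)^{1/(k-1)}\,s\,A_{S,B_S}(E).
\]
We apply Theorem~\ref{multiplier}(3) to the base ideals of the $U_j$, and then Bertini's theorem. This gives $f\in R$ of large degree $\tau$ such that $v_o(f),v_p(f)\geq s\tau$ and $(S,B_S+D_f/(s\tau))$ is klt.

Put $\Gamma=Z(f)/(s\tau)\sim_\qq L/s$. By inversion of adjunction, $(\overline W,S+B+\Gamma)$ is plt near $S$. Thus the non-klt locus of $(\overline W,B+\Gamma)$ is a complete subset of the affine variety $W$, so it is finite. It contains $o$ and $p$. For $m=\lfloor a/s\rfloor$, the divisor
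\[
mS-(K_{\overline W}+B+\Gamma)\sim_\qq(m+1-a/s)S-(K_{\overline W}+S+B)
\]
is ample. By Nadel vanishing, $H^0(\overline W,mS)\subset F_{1/s}$ surjects onto the functions on the non-klt scheme. So it separates $o$ and $p$.

Consequently, the homogeneous elements of positive degree at most $1/s$ generate an ideal $I$ which is primary to the irrelevant ideal $\fm$. Since $W$ has rational singularities, $R$ is Cohen--Macaulay and $H^k_\fm(R)$ lives in negative degrees~\cite{Wat83}. The Koszul complex $K_\bullet$ on these generators of $I$ has homology of finite length. Taking local cohomology shows that $R/I$ is a subquotient of $H^k_\fm(K_k)$, which vanishes in degrees at least $k/s$. Hence $R$ is generated in degrees at most $k/s$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{cones}]
Choose algebraically independent homogeneous elements $h_1,\dots,h_k$ with $\deg h_j=\lambda_j$. Their monomials show that
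\[
\dim(F_t\cap R')\geq\nu t^k/k!-o(t^k),\qquad \nu=1/(\lambda_1\cdots\lambda_k)\leq\alpha^{-k}.
\]
If $k=n$, we conclude by Lemma~\ref{basic} and Proposition~\ref{generation}. So assume that $k<n$.

Let $K$ be the algebraic closure of $\cc(h_1,\dots,h_k)$ in $\cc(X)$. The ring $R'=R\cap K$ is graded and normal, has fraction field $K$, and contains all functions of degree less than $\lambda_{k+1}$. We write $A$ for the log discrepancy of $(\overline X,\overline\Delta+S)$. By Lemma~\ref{basic}, every non-constant homogeneous $f$ and every divisorial $u$ satisfy
\begin{equation}\label{alphaineq}
u(f)/\deg f+u(L)\leq A(u)/\alpha .
\end{equation}

\textbf{Step 1:} We show that $K$ contains every $\varphi\in\cc(X)$ such that $u(\varphi)+A(u)>0$ for all horizontal $u$. We use Koll\'ar's extension argument~\cite{Kol86}.

Take a log resolution $\pi\colon Y\to\overline X$ on which the $h_j$ define a morphism $h\colon Y\to(\mathbb P^1)^k$. Let $H_j$ be the polar divisor of $h_j$, and write $K_Y+B_Y=\pi^*(K_{\overline X}+\overline\Delta+S)$. For a rational number $0<t\leq1/a$, put $N=\lceil-B_Y+t\pi^*L\rceil$. Note that
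\[
-B_Y+t\pi^*L\sim_\qq K_Y+(1+t)\pi^*L .
\]
We restrict successively to general fibers of $h_1,\dots,h_k$. By Kawamata--Viehweg vanishing, every section of $N$ on a general fiber of $h$ extends to a section of $N+\sum H_j$ on $Y$. So these global sections span the generic stalk of $h_*\oo_Y(N)$, which contains $\varphi$. Their orders along the divisors of $\overline X$ show that they are elements of $R$ of degree at most $\lambda_1+\dots+\lambda_k<\lambda_{k+1}$. Hence $\varphi\in K$.

\textbf{Step 2:} We descend a Calabi--Yau structure to $K$. Put $\beta=\alpha/2$. Choose a general effective $\Gamma\sim_\qq L$ with $u(\Gamma)\leq A(u)/4$ for all $u$, and set
\[
\Theta=\overline\Delta+S+(1-\beta)\Gamma+\beta L .
\]
Then $K_{\overline X}+\Theta\sim_\qq0$, and \eqref{alphaineq} gives
\begin{equation}\label{theta}
A(u)\geq A_{\overline X,\Theta}(u)\geq A(u)/4+\beta\,u(h_1)/\lambda_1 .
\end{equation}
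Horizontal valuations have $u(h_1)=0$ and $A(u)>0$. By Step 1, Theorem~\ref{cbf} applies, and we obtain $K_V+B_V+M_V\sim_\qq0$.

\textbf{Step 3:} We prove that $R'$ is finitely generated. Call a prime divisor $P$ over $V$ \emph{visible} if $\ord_P$ is proportional to the restriction of $\ord_Q$, for a prime divisor $Q\subset X$. Only finitely many visible divisors are exceptional over $V$, so we may assume that all of them lie on $V$. Let $G$ be the sum of the finitely many other prime divisors of $V$. Then $R'=H^0(V\setminus G,\oo_V)$, and $G$ is big because it supports the poles of the $h_j$. Since $\Theta\geq0$, the coefficients of $B_V$ outside $G$ are non-negative.

We may assume that the supports of $B_V$ and $G$ form a simple normal crossing divisor, and that $h_1$ defines a morphism $V\to\mathbb P^1$ with polar divisor $H$. By \eqref{theta}, all coefficients of $B_V-H/\lambda_1$ are less than one. Write this divisor as $B^+-B^-$, with effective parts having no common component. Then $B^-$ is supported on $G$, and
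\[
K_V+B^++\delta G+(M_V+H/\lambda_1+\delta G)\sim_\qq G':=B^-+2\delta G .
\]
The divisor $M_V+H/\lambda_1$ is nef and $G$ is big. So for small rational $\delta>0$, the left side is $\qq$-linearly equivalent to the log canonical divisor of a klt pair. By~\cite{BCHM10}, the section ring of $G'$ is finitely generated. As $G'$ has support $G$, this ring surjects onto $R'$.

\textbf{Step 4:} We construct a boundary on the projective cone $\overline W$ of $W=\Spec R'$. We give $R'$ the degree function of $R$, and denote the corresponding divisors by $S'$, $L'$ and $Z'(f)$. We may assume that there is a morphism $\rho\colon V\to\overline W$. Every prime divisor of $W$ is visible, because the visible valuations define the Krull domain $R'$.

The number $u(L)$ is the maximum of $0$ and the numbers $-u(f)/\deg f$, for non-constant homogeneous $f\in R$. The same formula holds for $u(L')$ and $R'$. Thus $-u(h_1)/\lambda_1\leq u(L')\leq u(L)$. Put $B^\flat=B_V-\beta\rho^*L'$. Given a prime divisor $P$ over $V$, choose $u$ attaining the minimum in Theorem~\ref{cbf}. For non-constant homogeneous $f\in R'$, the inequalities \eqref{theta} and \eqref{alphaineq} give
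\[
A_{V,B^\flat}(P)=A_{\overline X,\Theta}(u)+\beta u(L')\geq \frac{A(u)}4\geq\frac{\alpha}{4\deg f}\ord_P(Z'(f)).
\]
The function $A$ vanishes only on multiples of $\ord_S$, and these restrict to multiples of $\ord_{S'}$. On them $A_{\overline X,\Theta}(u)+\beta u(L')=0$. So $(V,B^\flat)$ is sub-log canonical, and $S'$ is its only log canonical place.

The divisor $\rho^*L'$ is nef, and it is $\qq$-linearly equivalent to the sum of an ample divisor and an effective divisor not containing $S'$. Hence there is an effective $\Omega\sim_\qq M_V+\beta\rho^*L'$ such that $(V,B^\flat+2\Omega)$ is sub-log canonical. Write $\rho_*(B^\flat+\Omega)=S'+B$. Then $B\geq0$ by visibility, and $K_{\overline W}+S'+B\sim_\qq0$. The log discrepancies of $(\overline W,S'+B)$ are at least half of those of $(V,B^\flat)$. Therefore $W$ is of klt type, and Proposition~\ref{generation} applies with $\alpha/8$ in place of $\alpha$.
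\end{proof}

\begin{proof}[Proof of Corollary~\ref{bounded}]
We may assume that $\alpha$ is rational. If $\lambda_1>t$, we take the subring $\cc$. Otherwise, let $k$ be the first index such that $\lambda_{k+1}$ exceeds both $t$ and $\lambda_1+\dots+\lambda_k$. By induction, this sum is at most $2^kt$. Thus the ring $R'\supset F_t$ of Theorem~\ref{cones} is generated in bounded degrees. By Lemma~\ref{basic}(2), it has boundedly many generators. It is Cohen--Macaulay with top local cohomology in negative degrees, so its minimal relations have degrees at most the sum of the degrees of the generators. Each generator has degree at least $\alpha$. Hence $\Spec R'$ is defined by polynomials of bounded degree in boundedly many variables.
\end{proof}

\section{Proof of the main theorem}

The following proposition takes the place of the canonical bundle formula. Its proof uses Viehweg's fiber products~\cite{Vie83}. The estimates on the product are a form of the additivity of weight functions, for which see~\cite{BM19}. We write $dh=dh_1\wedge\dots\wedge dh_k$.

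\begin{proposition}\label{product}
Let $(X,\Delta)$ be an affine klt pair with $K_X+\Delta\sim_\qq0$, and let $h\colon X\to\mathbb A^k$ be dominant. For $m\geq1$, let $\fa_m$ be the ideal of regular functions $\psi$ such that
\[
u(\psi)+mA_{X,\Delta}(u)\geq(m-1)u(dh)
\]
for every divisorial $u$ centered on $X$. Let $\fb\subset\cc[h]$ be a non-zero ideal with $l$ generators, $V$ its normalized blow-up, and $P\subset V$ a prime divisor. Let $0\neq g\in\cc[h]$ satisfy $\ord_P(g)\geq(m-1)A_{\mathbb A^k}(P)$.

Then there is a divisor $D\subset V$, not containing $P$, such that $u(\fa_m)\leq u(g\fb^l)$ for every divisorial $u$ centered on $X$ whose center on $V$ is not contained in $D$.
\end{proposition}

\begin{proof}
Write $A_{X,\Delta}(u)=u(\omega)$ and $\omega=dh\wedge\eta$. The $m$-fold fiber product of $X$ over $\mathbb A^k$ is smooth at the generic point of the diagonal. Let $T$ be the normalization of the component containing the diagonal, and set
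\[
\omega_T=dh\wedge{\rm pr}_1^*\eta\wedge\dots\wedge{\rm pr}_m^*\eta .
\]
This does not depend on the choice of $\eta$. Let $w$ be a divisorial valuation centered on $T$, with restrictions $u_1,\dots,u_m$ to the factors. Choosing $\eta$ on each factor as in Lemma~\ref{forms}, we get
\begin{equation}\label{additive}
w(\omega_T)\geq\sum_j u_j(\omega)-(m-1)w(dh).
\end{equation}
If $w$ lies over $P$, this gives $w(g)+w(\omega_T)>0$. The same inequality holds if $w$ is trivial on $\cc(h)$. Indeed, on the generic fiber we have $-\dv(\omega_T)=\sum{\rm pr}_j^*\Delta$, which is an effective klt boundary.

Let $\widetilde T\to T$ be a log resolution of $\omega_T$ and $\fb$. It maps to $V$. Write $\fb\oo_{\widetilde T}=\oo_{\widetilde T}(-F)$, and define
\[
J_j=H^0(\widetilde T,\lceil\dv(\omega_T)\rceil-jF).
\]
Equivalently, $J_j$ consists of the rational functions $\varphi$ with $w(\varphi)+w(\omega_T)>j\,w(\fb)$ for all divisorial $w$ centered on $T$. As $T$ is affine, Kawamata--Viehweg vanishing and the Koszul complex of $\fb$ give Skoda's identity $J_j=\fb J_{j-1}$ for $j\geq l$.

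Only finitely many prime divisors of $\widetilde T$ have $w(g)+w(\omega_T)\leq0$, and their images in $V$ do not contain $P$. For large $j$, choose $s\in H^0(V,\fb^j\oo_V)\subset\cc[h]$ whose zero divisor $D$, as a section of this ample line bundle, does not contain $P$ and has high order along those images. Then $gs\in J_j\subset\fb^{j-l}J_0$. We claim that restriction to the diagonal maps $J_0$ into $\fa_m$. Granting this, $gs\in\fb^{j-l}\fa_m$. If the center of $u$ is not contained in $D$, then $u(s)=j\,u(\fb)$, and the proposition follows.

To prove the claim, let $\varphi\in J_0$. It is regular on the generic fiber of $T$, so its restriction $\psi$ is regular on the generic fiber of $h$. This settles the valuations $u$ which are trivial on $\cc(h)$, as they have $u(dh)=0$. Suppose instead that $u=\ord_E$ restricts to $e\cdot\ord_Q$. We localize the base at $Q$, adjoin an $e$-th root $\tau$ of a uniformizer, and normalize a model of $X$ containing $E$. The resulting family is smooth at the generic point of a divisor $E'$, which is unramified over $E$. Its $m$-fold fiber product is therefore smooth at the generic point $\xi$ of the diagonal of $E'$.

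At $\xi$, the form $\omega_T$ is $\tau^{m\,u(\omega)-(m-1)u(dh)}$ times a generator of the sheaf of top forms with logarithmic poles along $\tau=0$. Near $\xi$, the function $\varphi$ has poles only along this smooth divisor. Hence
\[
u(\psi)\geq\ord_{\tau=0}(\varphi)>(m-1)u(dh)-mA_{X,\Delta}(u).
\]
If $E$ is a divisor on $X$, then $u(dh)\geq1$ and $A_{X,\Delta}(u)\leq1$, so $u(\psi)>-1$. Thus $\psi$ is regular on $X$ and lies in $\fa_m$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Relations between sequences are understood to hold for almost all $i$, that is, on a set in the ultrafilter. A sequence of numbers is \emph{infinite} if its limit is $+\infty$.

\textbf{Step 1:} We prove that $\oo_\infty$ is Noetherian and complete. Let $v_i$ and $R_i$ be as in Theorem~\ref{degeneration}, and write $v=(v_i)$. By part (2) of that theorem, $f\in\fp$ if and only if $v(f)$ is infinite. So $\fp$ is a prime ideal.

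Let $k$ be the number of indices $j\leq n$ for which $\lambda_j(R_i)$ is not infinite. If $k=0$, then $\oo_\infty=\kk$ and we are done. Otherwise, Theorem~\ref{cones} applies to $R_i$ for almost all $i$. Together with Lemma~\ref{basic}(2), it shows that $R_i'$ has a fixed number $N$ of generators, with degrees in a fixed interval $[\alpha_n,C]$. We may choose them homogeneous for both gradings, and we lift them to $y_1,\dots,y_N\in\oo$.

The ring $R'_i$ contains all elements of degree less than $\lambda_{k+1}(R_i)$. Subtracting initial forms, we find an infinite sequence $M=(M_i)$ such that
\begin{equation}\label{approx}
\oo_{X_i,x_i}=\cc[y]+\{f\mid v_i(f)\geq M_i\}.
\end{equation}
Moreover, a function $f$ is represented by a polynomial whose monomials have value at least $v_i(f)$. The ultrapower of the polynomial ring in $N$ variables therefore surjects onto $\oo_\infty$. It also surjects onto the power series ring over $\kk$, and the kernel of this second map goes into $\fp$. Hence $\oo_\infty$ is a quotient of $\kk[[y_1,\dots,y_N]]$.

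The ideal $\{v>t\}$ of $\oo_\infty$ lies between two powers of the maximal ideal whose exponents grow linearly in $t$. Its colength lies between the limits of $\dim F_{t/2}$ and $\dim F_{2t}$. By Lemma~\ref{basic}(2) and the existence of $k$ independent functions of bounded degree, these grow like $t^k$. Thus $\dim\oo_\infty=k$.

\textbf{Step 2:} We introduce the valuations which see the limit. A \emph{test valuation} $u=(u_i)$ is a sequence of divisorial valuations, non-negative on $\oo_{X_i,x_i}$, with $A_{X_i,\Delta_i}(u_i)=1$. Each $f\notin\fp$ satisfies $u(f)\leq2/c(f)$.

We say that a statement holds \emph{for deep $u$} if there is a finitely generated ideal $\fq\subset\fp$ such that it holds for all test valuations with $u(\fq)$ infinite. Finitely many such statements can be combined. Two lifts to $\oo_\fp$ of a non-zero element $\varphi\in\Frac\oo_\infty$ have the same value for deep $u$. We denote this value by $u(\varphi)$.

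Let $f\notin\fp$ be a non-unit, let $\fq\subset\fp$ be finitely generated, and let $c'>c(f)$. For every fixed $e\geq1$, Theorem~\ref{multiplier}(1) gives $\lct((f^e)+\fq)<c'/e$. So there is a test valuation with $u(f)\geq1/c'$ and $u(\fq)\geq e/c'$. Letting $e$ grow slowly with $i$, we find
\begin{equation}\label{deep}
\text{a test valuation $u$ with $u(\fq)$ infinite and $u(f)\geq1/c'$.}
\end{equation}
In particular, $c(f+p)\leq c(f)$ for every $p\in\fp$. By symmetry, $c$ descends to $\oo_\infty$.

\textbf{Step 3:} We prove a division criterion. Let $f,g\in\oo_\infty$ be non-zero, and let $t>1$ be a real number. We claim that
\begin{equation}\label{division}
u(f)+1\geq t\,u(g)\text{ for deep }u\quad\Longrightarrow\quad f\in g\,\oo_\infty .
\end{equation}
Choose lifts of $f$ and $g$, and an ideal $\fq$ as in the definition. There is an integer $e$ such that, for almost all $i$, the inequality holds for all $u_i$ with $A(u_i)=1$ and $u_i(\fq)\geq e$. Otherwise, a diagonal choice would give a counterexample with $u(\fq)$ infinite. Fix an integer $d\geq te$ and a number $1<t'<t$. Distinguishing whether $u(\fq)\geq e$ or not, we see that $f\in\mathcal J(((g^d)+\fq)^{t'/d})$. By Theorem~\ref{multiplier}(1),
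\[
f\in\mathcal J(g)+\mathcal J(\fq^{(t'-1)/d}).
\]
The first ideal is $(g)$. An element of the second has $v$-value at least $(t'-1)v(\fq)/d-1$, so it lies in $\fp$. This proves \eqref{division}.

If $f/g$ is integral over $\oo_\infty$ and $g$ is a non-unit, then $u(f)\geq u(g)$ for deep $u$. So \eqref{division} applies with $t=1+c(g)/2$, and $\oo_\infty$ is normal.

Next, let $D\subset X_\infty$ be a prime divisor, $\varphi$ a non-zero rational function, and $m$ a positive integer. Then
\begin{equation}\label{poles}
u(\varphi)\geq-m\text{ for deep }u\quad\Longrightarrow\quad\ord_D(\varphi)\geq-m .
\end{equation}
Indeed, suppose that $\ord_D(\varphi)=-e<-m$. Multiplying $\varphi$ by a regular function, we may assume that $\varphi=f/g^e$, where $f,g\in\oo_\infty$ have orders $0$ and $1$ along $D$. Then \eqref{division} with $t=e/m$ gives a contradiction.

\textbf{Step 4:} We compare differential forms. Lift a system of parameters of $\oo_\infty$ to $h_1,\dots,h_k\in\oo$. Adding general elements of $\fm_{x_i}^i$, we may assume that the maps $h\colon X_i\to\mathbb A^k$, defined near $x_i$, are dominant.

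On $X_\infty$ and its birational models we use the universally finite module of differentials over $\kk$, as in~\cite{dFEM11}. We take $K_{X_\infty}=\dv(dh)$, the ramification divisor of $X_\infty\to\Spec\kk[[h]]$. For a divisorial valuation $P$ over $X_\infty$, the logarithmic order $P(dh)$ is the log discrepancy of the restriction of $P$ to $\kk[[h]]$. We claim that, for non-zero $J,z_1,\dots,z_k\in\Frac\oo_\infty$,
\begin{equation}\label{jacobian}
dh=J\,\dlog z_1\wedge\dots\wedge\dlog z_k\quad\Longrightarrow\quad u(dh)\geq u(J)\text{ for deep }u .
\end{equation}

Let $\Omega$ be the ultraproduct of the modules $\Omega^1_{X_i,x_i}$. Let $\Omega_0$ be the submodule of forms $\theta$ such that $u(\theta)$ is infinite for deep $u$. It contains $\fp\Omega$ and $d\fp$. The ideals $\{v_i\geq M_i\}$ have reductions with $n$ generators, so their order is infinite for deep $u$. By \eqref{approx}, the $\oo_\infty$-module $\Omega/\Omega_0$ is generated by the $dy_j$. Hence the derivation $\oo_\infty\to\Omega/\Omega_0$ factors through the universally finite one.

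It follows that, after choosing lifts, the two sides of the identity in \eqref{jacobian} differ by an element of $(\Omega_0)_\fp\wedge\bigwedge^{k-1}\Omega_\fp$. Such an element has infinite order for deep $u$. Since $u(\dlog z_j)\geq0$, the claim follows.

\textbf{Step 5:} We construct pluri-anticanonical sections. Let $P$ be a divisorial valuation centered at the closed point of $X_\infty$. Let $f\in\oo_\infty$ be a non-zero non-unit, and let $0\leq t<c(f)$ be rational. We claim that there is a constant $C_P$ such that, for every $m\geq1$, some $\psi\in\oo\setminus\fp$ satisfies
\begin{equation}\label{sections}
P(\psi)\leq mP(dh)+C_P,\qquad u(\psi)-mt\,u(f)+m\geq(m-1)u(dh)
\end{equation}
for all test valuations $u$. Here we have fixed a lift of $f$.

After rescaling, $P$ restricts on $\kk[[h]]$ to $\ord_Q$, where $Q$ is a divisor on the normalized blow-up $V$ of an ideal $\fb\subset\kk[h]$ cosupported at the origin. Let $l$ be the number of generators of $\fb$. Let $g$ be the least power of $h_1$ with $P(g)\geq(m-1)P(dh)$. These data are defined over a finitely generated $\cc$-subalgebra of $\kk$. So they specialize, for almost all $i$, to data $\fb_i,V_i,Q_i$ over $\cc$ with the same orders and log discrepancy.

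We apply Proposition~\ref{product} to the klt pairs $(X_i,\Delta_i+t\dv(f_i))$ near $x_i$. Let $\fa=(\psi_1,\dots,\psi_n)\subset\oo$ be given by reductions at $x_i$ of the resulting ideals. Each $\psi_j$ satisfies the second inequality in \eqref{sections}. It remains to find one which satisfies the first.

Choose closed points $q_i\in Q_i$ outside the divisors $D$ of the proposition. They define a point $q\in Q(\kk)$. Choose an ideal $\mathfrak n\subset\kk[h]$ and an integer $e$ with $\mathfrak n\oo_V=\fm_q\fb^e\oo_V$, and specialize $\mathfrak n$ as well. If $u_i$ is centered at $q_i$, then $u_i(\fa)\leq u_i(g\fb^l)$. If it is not, then $u_i(\mathfrak n)=u_i(\fb^e)$. Thus, on $X_i$ near $x_i$,
\[
g\fb^{l+e}\quad\text{is integral over}\quad\fa\fb^e+g\fb^l\mathfrak n .
\]
The exponent in Theorem~\ref{multiplier}(2) does not depend on $i$. So the containments given there pass to $\oo_\infty$, where they imply the same integral dependence.

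The valuation $P$ is a divisor on the normalized blow-up of $\fb\oo_\infty$, and this divisor is finite over $Q$. So it contains a point over $q$. Let $\gamma$ generate $g\fb^l$ in the local ring at that point. Then $\gamma$ is integral over $\fa+\gamma\fm_q$. By Nakayama's lemma, it is integral over $\fa$. Therefore
\[
P(\fa)\leq P(g)+lP(\fb)\leq mP(dh)+P(h_1)+lP(\fb),
\]
and one of the $\psi_j$ proves the claim.

The case $t=0$, $m=2$ shows that $u(dh)\leq C_0$ for all test valuations $u$, where $C_0$ is a constant.

\textbf{Step 6:} We construct the boundary. Let $\fd_m$ consist of zero and the rational functions $\chi$ on $X_\infty$ such that
\[
\dv(\chi)\geq m\dv(dh),\qquad u(\chi)+m(1+\epsilon)\geq m\,u(dh)\ \text{ for deep }u .
\]
This is a graded sequence of ideals of $\oo_\infty$. Fix a non-zero $\delta\in\oo_\infty$ with $\dv(\delta)\geq2\dv(dh)$.

In the situation of Step 5, assume that $mt$ is an integer and that $m\geq C_0/\epsilon$. We claim that $\chi=\delta f\cdot\psi/f^{mt}$ lies in $\fd_m$. The second condition follows from \eqref{sections}. For the first, let $D\subset X_\infty$ be a prime divisor, with coefficient $e-1$ in $\dv(dh)$. Logarithmic coordinates at $D$ give an identity as in \eqref{jacobian} with $\ord_D(J)=e$. By \eqref{sections} and \eqref{jacobian}, we may apply \eqref{poles} to $\psi/(f^{mt}J^{m-1})$. This gives
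\[
\ord_D(\psi/f^{mt})\geq(m-1)e-m=m(e-1)-e .
\]
If $e\geq2$, the factor $\delta$ makes up for the term $-e$. If $e=1$, there is at most a simple pole, which can only occur along $\dv(f)$ and is cancelled by the factor $f$. This proves the claim.

Letting $m\to\infty$ and then $t\to c(f)$, we obtain
\begin{equation}\label{key}
P(\fd_\bullet)+c(f)P(f)\leq P(dh)
\end{equation}
for all non-zero non-units $f$ and all $P$ centered at the closed point. The inequality extends to every divisorial $P$ over $X_\infty$. To see this, approximate $P$ from above by monomial valuations at a closed point of its divisor on a log resolution.

Let $0\le t<c(f)$ be rational. Take a non-zero element $f'$ of some $\fd_m$ which is divisible by $f$. A convex combination of the inequalities \eqref{key} for $f$ and $f'$ gives $\kappa>0$ such that
\[
(1+\kappa)\bigl(P(\fd_\bullet)+tP(f)\bigr)\leq P(dh)\qquad\text{for all }P .
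\]
On a resolution of $X_\infty$, the right side is the log discrepancy of $P$ plus the order of the Jacobian ideal of $h$. By the last part of Theorem~\ref{multiplier}, for $m$ large and divisible we have
\[
P(\fd_m)/m+tP(f)<P(dh)\qquad\text{for all }P .
\]
We do this for each $f_j$, with a rational number $t_j\geq0$ such that $c(f_j)-\epsilon\leq t_j<c(f_j)$. Take a general $\chi\in\fd_m$, and set
\[
\Delta_\infty=\tfrac1m\dv(\chi)-\dv(dh)\geq0 .
\]
Then $K_{X_\infty}+\Delta_\infty$ is $\qq$-Cartier, and the log discrepancy of $P$ is $P(dh)-P(\chi)/m$. By Bertini's theorem on a log resolution, each pair $(X_\infty,\Delta_\infty+t_j\dv(f_j))$ is klt. So $(X_\infty,\Delta_\infty)$ is klt, and $\lct(X_\infty,\Delta_\infty;f_j)\geq c(f_j)-\epsilon$.

\textbf{Step 7:} We bound the thresholds from above. Let $f$ be a non-zero non-unit, and put $t=\lct(X_\infty,\Delta_\infty;f)$. Present a log resolution of $\chi$, $f$ and $dh$ as the blow-up of an ideal $(b_1,\dots,b_s)$. Replacing the ideal by a power, we may assume that its standard charts are small enough for the following to hold. Each chart has coordinates $z_1,\dots,z_k$ such that the divisors of $\chi$, $f$ and $dh$ are supported on $z_1\cdots z_k=0$.

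Define $J$ on each chart by the identity in \eqref{jacobian}. Log canonicity means that a power of $J\chi^{-1/m}f^{-t}$ is regular on the chart. A deep valuation $u$ is non-negative on this function for the chart whose $b_j$ has least value. Therefore, for deep $u$,
\[
u(\chi)/m+t\,u(f)\leq u(J)\leq u(dh)\leq u(\chi)/m+1+\epsilon .
\]
By \eqref{deep}, we get $t\leq(1+\epsilon)c(f)$. Since $c(f)\leq1$, this completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{dimension}]
We use the notation of Step 1. The local volume of $x_i\in(X_i,\Delta_i)$ agrees, up to a factor $2^n$, with $\lim_{t\to\infty} n!\dim F_t/t^n$ computed in $R_i$. If $k=n$, this number is at least $1/(\lambda_1\cdots\lambda_n)$, which has a positive limit. Conversely, suppose that it is bounded below. By Lemma~\ref{basic} and Proposition~\ref{generation}, the $R_i$ are generated in bounded degrees, so $k=n$.

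Finally, by~\cite{OAI26} there is $\tau(n,\epsilon)>0$ such that every $n$-dimensional $\epsilon$-log canonical singularity has a non-unit with threshold at least $\tau(n,\epsilon)$. These functions define a non-zero non-unit of the domain $\oo_\infty$.
\end{proof}

\begin{thebibliography}{BCHM10}

\bibitem[Amb04]{Amb04} F. Ambro, \emph{Shokurov's boundary property}, J. Differential Geom. 67 (2004).

\bibitem[BCHM10]{BCHM10} C. Birkar, P. Cascini, C. Hacon, and J. McKernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. 23 (2010).

\bibitem[Blu18]{Blu18} H. Blum, \emph{Existence of valuations with smallest normalized volume}, Compos. Math. 154 (2018).

\bibitem[BJ20]{BJ20} H. Blum and M. Jonsson, \emph{Thresholds, valuations, and K-stability}, Adv. Math. 365 (2020).

\bibitem[BM19]{BM19} M. Brown and E. Mazzon, \emph{The essential skeleton of a product of degenerations}, Compos. Math. 155 (2019).

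\bibitem[dFEM11]{dFEM11} T. de Fernex, L. Ein, and M. Musta\c{t}\u{a}, \emph{Log canonical thresholds on varieties with bounded singularities}, in: Classification of algebraic varieties, Eur. Math. Soc., 2011.

\bibitem[dFM09]{dFM09} T. de Fernex and M. Musta\c{t}\u{a}, \emph{Limits of log canonical thresholds}, Ann. Sci. \'Ec. Norm. Sup\'er. 42 (2009).

\bibitem[FW26]{FW26} Z. Fan and L. Wang, \emph{Boundedness of Fano fibration germs}, arXiv:2612.45932.

\bibitem[HLM20]{HLM20} J. Han, J. Liu, and J. Moraga, \emph{Bounded deformations of $(\epsilon,\delta)$-log canonical singularities}, J. Math. Sci. Univ. Tokyo 27 (2020).

\bibitem[HLQ23]{HLQ23} J. Han, Y. Liu, and L. Qi, \emph{ACC for local volumes and boundedness of singularities}, J. Algebraic Geom. 32 (2023).

\bibitem[JM12]{JM12} M. Jonsson and M. Musta\c{t}\u{a}, \emph{Valuations and asymptotic invariants for sequences of ideals}, Ann. Inst. Fourier 62 (2012).

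\bibitem[JoM08]{JoM08} S.-Y. Jow and E. Miller, \emph{Multiplier ideals of sums via cellular resolutions}, Math. Res. Lett. 15 (2008).

\bibitem[KK12]{KK12} K. Kaveh and A. Khovanskii, \emph{Newton--Okounkov bodies, semigroups of integral points, graded algebras and intersection theory}, Ann. of Math. 176 (2012).

\bibitem[Kaw98]{Kaw98} Y. Kawamata, \emph{Subadjunction of log canonical divisors, II}, Amer. J. Math. 120 (1998).

\bibitem[Kol86]{Kol86} J. Koll\'ar, \emph{Higher direct images of dualizing sheaves, I}, Ann. of Math. 123 (1986).

\bibitem[Kol08]{Kol08} J. Koll\'ar, \emph{Which powers of holomorphic functions are integrable?}, arXiv:0805.0756.

\bibitem[KM98]{KM98} J. Koll\'ar and S. Mori, \emph{Birational geometry of algebraic varieties}, Cambridge Univ. Press, 1998.

\bibitem[LM09]{LM09} R. Lazarsfeld and M. Musta\c{t}\u{a}, \emph{Convex bodies associated to linear series}, Ann. Sci. \'Ec. Norm. Sup\'er. 42 (2009).

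\bibitem[LX18]{LX18} C. Li and C. Xu, \emph{Stability of valuations: higher rational rank}, Peking Math. J. 1 (2018).

\bibitem[LT81]{LT81} J. Lipman and B. Teissier, \emph{Pseudo-rational local rings and a theorem of Brian\c{c}on--Skoda about integral closures of ideals}, Michigan Math. J. 28 (1981).

\bibitem[LiuX19]{LiuX19} Y. Liu and C. Xu, \emph{K-stability of cubic threefolds}, Duke Math. J. 168 (2019).

\bibitem[Mor18]{Mor18} J. Moraga, \emph{A boundedness theorem for cone singularities}, arXiv preprint, December 2018.

\bibitem[OAI26]{OAI26} OpenAI, \emph{Uniform Cartier sections for Fano type contractions}, preprint, September 2026, github.com/openai/math.

\bibitem[Tak06]{Tak06} S. Takagi, \emph{Formulas for multiplier ideals on singular varieties}, Amer. J. Math. 128 (2006).

\bibitem[Vie83]{Vie83} E. Viehweg, \emph{Weak positivity and the additivity of the Kodaira dimension for certain fibre spaces}, Adv. Stud. Pure Math. 1 (1983).

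\bibitem[Wat83]{Wat83} K. Watanabe, \emph{Rational singularities with $k^*$-action}, in: Commutative algebra (Trento, 1981), Dekker, 1983.

\bibitem[Xu20]{Xu20} C. Xu, \emph{A minimizing valuation is quasi-monomial}, Ann. of Math. 191 (2020).

\bibitem[XZ24]{XZ24} C. Xu and Z. Zhuang, \emph{Boundedness of log Fano cone singularities and discreteness of local volumes}, arXiv:2404.17134.

\bibitem[XZ25]{XZ25} C. Xu and Z. Zhuang, \emph{Stable degenerations of singularities}, J. Amer. Math. Soc. 38 (2025).

\bibitem[Zhu24]{Zhu24} Z. Zhuang, \emph{On boundedness of singularities and minimal log discrepancies of Koll\'ar components}, J. Algebraic Geom. 33 (2024).

\end{thebibliography}
\end{document}
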